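\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bB}{\mathbb B}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\Nm}{Nm}

\title[A cocompact complex reflection group]{A cocompact reflection group in complex hyperbolic $7$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

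\begin{document}
\begin{abstract}
We construct a cocompact lattice in $\PU(n,1)$ generated by complex reflections for every $n\le 7$. For $n=7$ it is the projective unitary group of the unimodular hyperbolic lattice over $\bZ[\zeta_5]$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex reflection is a unitary transformation of finite order whose fixed space is a hyperplane. The mirrors of complex reflections have real codimension two in the complex ball $\bB^n$, so they do not cut it into chambers. As a result there is no analogue of a Coxeter polytope, and it is hard to decide whether a reflection group has finite covolume. The dimensions in which $\PU(n,1)$ contains lattices generated by reflections are discussed in \cite{Bel16,MPP}.

In this paper we consider the cocompact case of this problem. The classical examples come from hypergeometric functions and their generalizations \cite{DM86,Mos86,Thu98,CHL05}, and the cocompact ones known to us from the literature have $n\le4$. Allcock \cite{All00a,All00b} found examples in dimensions as large as $13$. His proofs use the cusps, and none of his groups is cocompact.

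Let $\zeta=e^{2\pi i/5}$ and $\varphi=\frac{1+\sqrt5}2$. Let $L=\bZ[\zeta]^8$, with the Hermitian form
\[
-\varphi|x_0|^2+|x_1|^2+\dots+|x_7|^2 .
\]
The Galois conjugate form is positive definite, so $\PU(L)$ is a cocompact lattice in $\PU(7,1)$. Our main result, proved in Section~\ref{sec:main}, is

\begin{theorem}\label{thm:main}
The group $\PU(L)$ is generated by complex reflections. For every $n\le7$ there is a cocompact arithmetic lattice in $\PU(n,1)$ generated by complex reflections.
\end{theorem}

We do not decide whether such lattices exist for $n\ge8$, see Remark~\ref{rem:limit}.

The same form in three variables was studied by Yamazaki and Yoshida \cite{YY84}, in connection with one of Hirzebruch's ball quotients. The corresponding quadratic form over $\bZ[\varphi]$ gives Bugaenko's compact Coxeter polytope in real hyperbolic $7$-space \cite{Bug84}.

The proof uses no fundamental domain. By Nori's weak Lefschetz theorem \cite{Nor83}, an arrangement of mirrors is connected if its image in the ball quotient has positive normal bundle, and the Siegel--Weil formula computes the relevant degrees. Applying this four times shows that $\U(L)$ is generated by reflections, scalars, and a level~$2$ congruence subgroup acting on a $3$-ball.

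Modulo its own reflections, this congruence subgroup is a quotient of the fundamental group of the frame complex of the unitary space $\bF_{16}^4$. Piterman and Welker \cite{PW} leave open whether that complex is simply connected. We get around this by using the diagonal symmetries which the complex inherits from reflections of $L$. We prove that a connected regular cover is trivial if these symmetries centralize its deck group and have suitable fixed vertices. The last step uses the simple connectivity theorem of Bennett and Shpectorov \cite{BS04}.

\medskip
The plan of the paper is as follows. In Section~\ref{sec:setup} we recall the density formula and deduce a connectedness criterion from Nori's theorem. In Section~\ref{sec:roots} we apply it to the roots of $L$ and of three sublattices. Section~\ref{sec:level} treats the level~$2$ groups in ranks $2$ and $3$. Section~\ref{sec:squares} contains the argument about the frame complex, and in Section~\ref{sec:main} we put the pieces together.

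\section{General setup}\label{sec:setup}

\subsection{Lattices and mirrors}\label{sec:lattices}

Let $\cO=\bZ[\zeta]$, $F=\bQ(\sqrt5)$ and $\cO_F=\bZ[\varphi]$. Write $\Nm$ for the absolute value of the norm from $F$ to $\bQ$. The ring $\cO$ is principal, and its units of absolute value $1$ form the group $\mu_{10}$. The primes $2$ and $3$ are inert in $\cO$. The only prime of $F$ which ramifies in $\cO$ is $\sqrt5$. One has
\[
\cO/2=\bF_{16},\qquad \cO_F/2=\bF_4,\qquad \bF_{16}^*=\mu_5\times\bF_4^*,
\]
and $\bF_4^*$ is represented by $1,\varphi,\varphi^{-1}$.

A \emph{lattice} $M$ is a free $\cO$-module with a nondegenerate $\cO$-valued Hermitian form $\la\ ,\ \ra$, linear in the first variable. We call $h(x)=\la x,x\ra$ the \emph{norm} of $x$. A lattice of rank $k$ is \emph{hyperbolic} if it has signature $(k-1,1)$ and its Galois conjugate is positive definite. Then $\U(M)$ acts properly and cocompactly on the ball $\bB(M)\simeq\bB^{k-1}$ of negative lines. A vector $x\in M\otimes\bQ$ of positive norm defines a \emph{rational hyperplane} $x^\perp\subset\bB(M)$. Two distinct rational hyperplanes meet iff the vectors span a positive definite plane.

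A lattice is \emph{$2$-elementary} if $2M^*\subset M$. It is then unimodular at the odd primes. Over $\cO\otimes\bZ_2$ it is the sum of a unimodular lattice of some rank $c(M)$ and a unimodular lattice scaled by $2$.

A \emph{unit vector} is a vector of norm $1$, and a \emph{root} is a vector of norm $2$. We call a root $r$ \emph{odd} if $r\notin2M^*$. For a unit vector or a root $x$, let $s_x\in\U(M)$ be the reflection of order $2$ with mirror $x^\perp$. For a unit vector $e$, multiplication of $e$ by any element of $\mu_{10}$ is an isometry fixing $e^\perp$. Let $W(M)$ be the group generated by all of these reflections.

\begin{lemma}\label{lem:complement}
Let $r$ be a root of a $2$-elementary lattice $M$. Then $M'=r^\perp$ is $2$-elementary. If $r$ is odd then $c(M')=c(M)-2$ and $\Nm\det M'=4\Nm\det M$.
\end{lemma}
\begin{proof}
If $r$ is not odd then $M=\cO r\oplus M'$. The same splitting holds at the odd primes in any case. If $r$ is odd, choose a $2$-adic vector $x$ with $\la x,r\ra=1$. The plane spanned by $r,x$ has unit determinant $2h(x)-1$, so it is an orthogonal summand. The complement of $r$ in this plane is generated by a vector whose norm is twice a unit.
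\end{proof}

Let $P_k=\la-\varphi\ra\oplus\la1\ra^{k-1}$, so that $L=P_8$. We use two standard facts.
\begin{enumerate}
\item[(a)] Every unimodular hyperbolic lattice of rank $k$ is isometric to $P_k$.
\item[(b)] The reduction modulo $2$, $\U(P_k)\to\GU_k(4)$, is surjective.
\end{enumerate}
For (a), the totally positive units of $\cO_F$ are squares, so the determinant is $-\varphi$ up to the norm of a unit. By \cite{Jac62} this determines the genus. For $k\ge2$ the genus has one class by \cite{Shi64}, since $\cO$ is principal and every local unit $u$ with $u\bar u=1$ is the determinant of a local isometry. Fact (b) follows from strong approximation for $\SU$, together with the reflections of order~$5$.

\subsection{Densities of arrangements}

Let $M$ be hyperbolic of rank $k$, and let $\lambda$ be the tautological line bundle on $\bB(M)$. It is ample on the quotient $X$ by any neat subgroup of finite index in $\U(M)$. If a divisor $Z$ on $\bB(M)$ descends to $X$, define its \emph{density} to be
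\[
\rho(Z)=\frac{Z\cdot\lambda^{k-2}}{\lambda^{k-1}} .
\]
This does not depend on the choice of $X$.

Let $S\subset M\otimes\bQ$ be a finite union of cosets of a finite index sublattice of $M$. Let $\nu\in F$ be totally positive, with $h(S)\subset\nu+\cO_F$. For a prime $p$ of $F$ with $\Nm p=q$, let $S_p$ be the $p$-adic closure of $S$, and put
\[
\delta_p=\lim_{t\to\infty}q^{-t(2k-1)}\,
\#\{x\in S_p/p^tM_p\mid h(x)\equiv\nu\bmod p^t\}.
\]
For $k\ge3$, the Siegel--Weil formula \cite{Wei65} gives
\begin{equation}\label{eq:siegel}
\rho\Big(\sum_{x\in S,\ h(x)=\nu}x^\perp\Big)
=10\,B_k\,\frac{(\Nm\nu)^{k-1}}{\Nm\det M}\prod_p\delta_p,
\qquad
B_k=\frac{\sqrt5}{10\,(k-1)!^2}\Big(\frac{4\pi^2}{\sqrt{125}}\Big)^{k}.
\end{equation}
If $S$ is $\mu_{10}$-invariant then each hyperplane occurs ten times on the left. Note that \eqref{eq:siegel} implies that $S$ contains a vector of norm $\nu$ whenever all $\delta_p$ are positive.

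Let us explain the constant. The mean value form of the formula says that the vectors $x$, averaged over the arithmetic quotient, are distributed according to $\prod\delta_p$ times the measure $dx/dh$ on the real quadric $h=\nu$. Here the measures give $M$ and $\cO_F$ covolume $1$. Their Euclidean covolumes are $(\sqrt{125}/4)^k\Nm\det M$ and $\sqrt5$. Now count the hyperplanes which meet the ball $|z|\le\epsilon$ in $\bB^{k-1}$. To leading order in $\epsilon$, the mean count is $(k-1)\rho\,\epsilon^2$. The indefinite place contributes $\pi^k\nu^{k-1}\epsilon^2/(k-2)!$ to the measure, and the definite place contributes $\pi^k\nu'^{\,k-1}/(k-1)!$, where $\nu'$ is the conjugate of $\nu$. This gives \eqref{eq:siegel}. Numerically,
\[
B_3>2.46,\quad B_4>0.9656,\quad B_5>0.2130,\quad B_6>0.0300,\quad B_7>0.00295.
\]

\begin{lemma}\label{lem:local}
Let $M$ be $2$-elementary of rank $k\ge3$. Suppose that $S_p=M_p$ for the odd primes $p$, and that $\nu$ is a unit at $\sqrt5$.
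\begin{enumerate}
\item If $k\ge4$ then $\prod_{p\ne2}\delta_p>0.94$. If $k=3$ and $\nu$ is a unit at all odd primes then $\prod_{p\ne2}\delta_p>0.78$.
\item If $S=x_0+M$ with $x_0\in M^*\setminus M$ then $\delta_2=1$.
\item If $S=M\setminus2M^*$, $\nu=2$, and $c(M)$ is even and positive, then $\delta_2\ge1$.
\item If $M$ is unimodular, $\nu=1$, and $S$ is the preimage of $m$ nonisotropic lines in $M/2M$, then $\delta_2=20m/16^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we count the smooth solutions modulo $p$ and use Hensel's lemma.

(1) Let $p$ be odd and unramified, with $\chi=1$ if it splits and $\chi=-1$ if it is inert. The smooth solutions contribute $1-\chi^kq^{-k}$ if $p\nmid\nu$, and $(1-\chi^kq^{-k})(1-\chi^{k-1}q^{1-k})$ if $p\mid\nu$. One has $q\ge9$, and at most two primes have a given norm. Since $\sum_{q\ge9}q^{-3}<\frac1{128}$, the product over these primes exceeds $0.98$ in both cases. At $\sqrt5$ we count the representations of a nonzero element by a nondegenerate quadratic form on $\bF_5^k$. This gives $\delta_{\sqrt5}\ge1-5^{-\lfloor k/2\rfloor}$.

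(2) There is $z\in2M^*\subset M$ with $\operatorname{Tr}\la z,x_0\ra\equiv1\pmod2$. For $t\in\cO_F$ and $x\in S$ one has $h(x+tz)\equiv h(x)+t\pmod2$. So $h$ is smooth on $S$, and its values are equidistributed.

(3) For even $c$, the number of nonzero isotropic vectors in $\bF_{16}^c$ is $(4^c-1)(4^{c-1}+1)$. Hence $\delta_2=(1-4^{-c})(1+4^{1-c})\ge1$.

(4) Each nonisotropic line contains five vectors of norm $1$.
\end{proof}

\subsection{A Lefschetz theorem for mirrors}

We use Nori's weak Lefschetz theorem \cite{Nor83} in the following form. Let $U$ be a connected complex surface with a local biholomorphism to a smooth projective surface $Y$. If $U$ contains a compact connected effective divisor $C$ such that $\cO_U(C)|_C$ is ample, then the image of $\pi_1(U)$ has finite index in $\pi_1(Y)$.

\begin{proposition}\label{prop:nori}
Let $M$ be hyperbolic of rank $k\ge3$ and let $N\subset\U(M)$ be a subgroup. Let $\cH$ be a nonempty finite union of $N$-orbits of rational hyperplanes. Suppose that $N$ contains a finite index subgroup of the stabilizer of each $H\in\cH$. Suppose also that there are positive $N$-invariant weights $w(H)$ such that, for every $H\in\cH$, the density on $H$ satisfies
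\begin{equation}\label{eq:positive}
\rho\Big(\sum_{H'\ne H}w(H')\,(H'\cap H)\Big)>w(H).
\end{equation}
Then $N$ has finite index in $\U(M)$, and the union of the hyperplanes in $\cH$ is connected.
\end{proposition}
\begin{proof}
We may take the weights to be integers. Choose a neat subgroup $\Gamma\subset\U(M)$ of finite index and put $X=\bB(M)/\Gamma$. The sum $\sum w(H)H$ descends to a compact divisor $D$ on the covering space $X'=\bB(M)/(N\cap\Gamma)$. The normal bundle of a hyperplane is $\lambda^{-1}$. So \eqref{eq:positive} says that $D\cdot D_i\cdot\lambda^{k-3}>0$ for every irreducible component $D_i$ of $D$.

Let $Y\subset X$ be a general surface cut out by sections of a multiple of $\lambda$, and let $Y'\subset X'$ be its preimage. Then $\pi_1(Y)\to\pi_1(X)$ is surjective. By Bertini's theorem the curves $D_i\cap Y'$ are irreducible, so $\cO(D)$ is ample on $D\cap Y'$. Apply Nori's theorem to a small neighborhood of a connected component of $D\cap Y'$. It follows that the stabilizer $N_0\subset N\cap\Gamma$ of some connected component $Z$ of $\bigcup H$ has finite index in $\Gamma$.

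On the projective manifold $\bB(M)/N_0$, the image of $Z$ is disjoint from the image of the rest of $\bigcup H$. If the latter were nonempty, we would get two disjoint divisors, each with positive square against $\lambda^{k-3}$. This contradicts the Hodge index theorem.
\end{proof}

\section{Arrangements of roots}\label{sec:roots}

\subsection{A chain of lattices}\label{sec:chain}

Write $L=\Pi_1\oplus\Pi_2\oplus\Pi_3\oplus\Pi_4$, where $\Pi_j=\la1\ra^2$ for $j\le3$ and $\Pi_4=\la-\varphi\ra\oplus\la1\ra$. Define orthogonal vectors $r_j,g_j\in\Pi_j$ by
\[
r_j=(1,-1),\quad g_j=(1,1)\quad(j\le3),\qquad
r_4=(\varphi^{-1},\varphi),\quad g_4=(\varphi,1).
\]
All of them are roots, except that $h(g_4)=-2\varphi$. For $0\le j\le4$ let
\[
M_j=\{r_1,\dots,r_j\}^\perp=\cO g_1\oplus\dots\oplus\cO g_j\oplus\Pi_{j+1}\oplus\dots\oplus\Pi_4 .
\]
This is a $2$-elementary hyperbolic lattice of rank $8-j$, with $c(M_j)=8-2j$ and $\Nm\det M_j=4^j$. For $j\le3$ the vector $r_{j+1}$ is an odd root of $M_j$. The lattice $M_4$ is $P_4$ with the form multiplied by $2$.

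\subsection{Connectedness}

\begin{lemma}\label{lem:connected}
For $0\le j\le3$, the union of the mirrors of the odd roots of $M_j$ is connected.
\end{lemma}
\begin{proof}
We check \eqref{eq:positive} for $N=\U(M_j)$, with all weights equal to $1$. Let $r$ be an odd root and $M'=r^\perp$. By Lemma~\ref{lem:complement}, $M'$ has rank $k=7-j$, with $c(M')=2k-8$ and $\Nm\det M'=4^{8-k}$. We count two kinds of odd roots $r'$ whose mirrors meet that of $r$.

The roots with $\la r',r\ra=1$ are odd and have distinct mirrors. They are the vectors $\frac12r+x$, where $x$ has norm $\frac32$ and lies in a certain coset $x_0+M'$ with $x_0\in M'^*\setminus M'$. By \eqref{eq:siegel} and Lemma~\ref{lem:local}(1,2), their density on $\bB(M')$ is at least $0.94\,\alpha_k$, where
\[
\alpha_k=10\,B_k\,(9/4)^{k-1}\,4^{k-8}.
\]

Next consider the roots $r'\in M'$. For $k\ge5$ we count only the odd roots of $M'$. By Lemma~\ref{lem:local}(1,3), their mirrors have density at least $0.94\,\beta_k$, where $\beta_k=4^{2k-9}B_k$. For $k=4$, halving the form makes $M'$ unimodular, and its roots become unit vectors. Such a root is odd in $M_j$ iff it is not orthogonal modulo $2$ to the nonisotropic vector $2x_0$. The space $\bF_{16}^4$ has $3264$ nonisotropic lines, and $208$ of them are orthogonal to a given one. So by Lemma~\ref{lem:local}(1,4) the density is at least $0.94\,\beta_4$, where $\beta_4=20\cdot3056\cdot16^{-4}B_4$.

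We get
\[
\beta_7>3,\qquad\beta_6>1.9,\qquad
\alpha_5+\beta_5>0.85+0.85,\qquad
\alpha_4+\beta_4>0.42+0.90 .
\]
Each of these is still greater than $1$ after multiplying by $0.94$.
\end{proof}

\subsection{Transitivity}

\begin{proposition}\label{prop:transitive}
For $0\le j\le3$, the group $W(M_j)$ is transitive on the mirrors of odd roots of $M_j$.
\end{proposition}
\begin{proof}
Put $M=M_j$. By Lemma~\ref{lem:connected} it suffices to consider two odd roots $r,r'$ with distinct intersecting mirrors. Let $a=\la r,r'\ra$.

Suppose that $a\ne0$. Both conjugates of $|a|^2\in\cO_F$ lie in $(0,4)$. The inert primes $2$ and $3$ are not of the form $|a|^2$, so
\[
|a|^2\in\{1,\ \varphi^{\pm2},\ \tfrac12(5\pm\sqrt5)\}.
\]
If $|a|=1$ or $\varphi^{\pm1}$ then $s_rs_{r'}$ has order $3$ or $5$. So $s_r$ and $s_{r'}$ are conjugate in the group they generate. In the remaining case we can multiply $r'$ by a root of unity so that $a=1-\zeta^l$ with $5\nmid l$. Then $r,r'$ have the same Gram matrix as the vectors $(1,-1)$, $(1,\zeta^{-l})$ in $\la1\ra^2$. These form a basis, because $1+\zeta^{-l}$ is a unit. A reflection in the unit vector $(0,1)$ sends the first to the second.

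Now suppose that $a=0$. The image of the map $M\to\cO^2$, $x\mapsto(\la x,r\ra,\la x,r'\ra)$, contains $2\cO^2$. Modulo $2$ it surjects onto each factor. So, after multiplying $r'$ by a root of unity, the image contains $(1,t)$ for some $t\in\{1,\varphi,\varphi^{-1}\}$. The fiber over $(1,t)$ is
\[
\tfrac12(r+tr')+x_0+K,\qquad K=\{r,r'\}^\perp,\quad x_0\in K^*.
\]
If $x_0\in K$ then $e=\frac12(r+tr')$ lies in $M$. Its norm $\frac12(1+t^2)$ is integral only for $t=1$. Then $e$ is a unit vector and $s_e(r)=-r'$.

Let $x_0\notin K$. The lattice $K$ is hyperbolic and $2$-elementary, of rank at least $3$. The number $\nu=\frac12(3-t^2)$ equals $1$ or $\frac12\varphi^{\pm2}$. By Lemma~\ref{lem:local}(1,2) and \eqref{eq:siegel}, the coset $x_0+K$ contains a vector of norm $\nu$. Thus $M$ has a root whose products with $r$ and $r'$ are $1$ and $t$. By the case $a\ne0$, its mirror is equivalent to both given mirrors.
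\end{proof}

\section{The level two groups}\label{sec:level}

\subsection{Covers of the frame graph}\label{sec:covers}

\begin{definition}
Let $\Gamma_k$ be the kernel of $\U(P_k)\to\GU_k(4)$. Let $N_k\subset\Gamma_k$ be the subgroup generated by $-1$ and the reflections $s_e$ in the unit vectors of $P_k$. It is normal in $\U(P_k)$.

Let $\cA_k$ be the graph whose vertices are the mirrors of the unit vectors of $P_k$. Let $\Delta_k$ be the graph whose vertices are the nonisotropic points of the projective space of $P_k/2P_k=\bF_{16}^k$. In both graphs, the edges join orthogonal pairs.
\end{definition}

The clique complex of $\Delta_k$ is the frame complex of \cite{PW}. The graphs $\Delta_2$ and $\Delta_3$ have $12$ and $208$ vertices. If the mirrors of two unit vectors are distinct and meet, then they are orthogonal. Indeed, the product of the vectors is an algebraic integer whose conjugates all have absolute value less than $1$.

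By fact (a) of Section~\ref{sec:lattices}, the complement of any unit vector $e$ is isometric to $P_{k-1}$. So $\U(P_k)$ is transitive on the unit vectors. Applying fact (b) to $P_k$ and to $e^\perp$, we see that $\cA_k\to\Delta_k$ is surjective on vertices and that $\Gamma_k$ is transitive on each fiber. The stabilizer in $\Gamma_k$ of the mirror of $e$ is $\la s_e\ra\times\Gamma_{k-1}$.

\begin{lemma}\label{lem:cover}
Let $k\ge3$ and suppose that $N_{k-1}=\Gamma_{k-1}$. Let $N$ be a normal subgroup of $\Gamma_k$ containing $N_k$. Then $\cA_k/N\to\Delta_k$ is a regular covering of graphs, possibly disconnected, with group $\Gamma_k/N$. If $k\ge4$ then triangles lift to triangles.
\end{lemma}
\begin{proof}
The isometry which fixes $e$ and equals $-1$ on $e^\perp$ is $-s_e\in N_k$. So $N$ contains the stabilizer in $\Gamma_k$ of every vertex, and $\Gamma_k/N$ acts simply transitively on each fiber. The stabilizer of $e$ is transitive on the neighbors of $e$ which have a given image in $\Delta_k$. Hence the map is bijective on the neighbors of each vertex. If $k\ge4$, the complement of two orthogonal unit vectors is $P_{k-2}$. It contains a unit vector over every vertex of $\Delta_{k-2}$, so triangles lift.
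\end{proof}

\subsection{Rank two}

\begin{lemma}\label{lem:rank2}
The group $\PU(P_2)$ is the $(2,3,10)$ triangle group, generated by the reflection in the root $r=(\varphi^{-1},\varphi)$ and a reflection of order $10$ in $e=(0,1)$. One has $N_2=\Gamma_2$. The mirrors over any one vertex of $\Delta_2$ have density $\frac14$.
\end{lemma}
\begin{proof}
The two reflections are rotations by $\pi$ and $2\pi/10$ about the points $(\varphi:1)$ and $(1:0)$ of the disk. For the metric of curvature $-1$, the distance $d$ between these points satisfies $\cosh^2(d/2)=\varphi^2/2$, that is, $\cosh d=\varphi$. Since $\varphi\sin\frac\pi{10}=\cos\frac\pi3$, the rotations generate the $(2,3,10)$ triangle group. This is a maximal Fuchsian group \cite{Sin72}, so it equals $\PU(P_2)$.

Its quotient by the image of $N_2$ is the $(2,3,5)$ triangle group $A_5$. This simple group maps nontrivially, hence injectively, to $\PGU_2(4)$. The only scalars in $\Gamma_2$ are $\pm1$, so $N_2=\Gamma_2$.

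On the quotient orbifold, $\deg\lambda=\frac12(1-\frac12-\frac13-\frac1{10})=\frac1{30}$, and the mirrors of unit vectors give one point, of degree $\frac1{10}$. So their total density is $3$. It is shared equally among the $12$ vertices of $\Delta_2$.
\end{proof}

\subsection{Rank three}

The estimate in the next proof is of the same kind as the index bound in \cite{Nor83} and the bound on the order of a regular graph in \cite{CKNV16}.

\begin{proposition}\label{prop:rank3}
One has $N_3=\Gamma_3$.
\end{proposition}
\begin{proof}
The graph $\cA_3$ is connected by Proposition~\ref{prop:nori}, since the density in \eqref{eq:positive} is $3$. Put $C=\Gamma_3/N_3$. By Lemmas~\ref{lem:cover} and~\ref{lem:rank2}, the graph $\cA_3/N_3$ is a $12$-regular cover of $\Delta_3$ with group $C$. Let $A$ be its adjacency operator.

On the $12$-regular tree, take the function with the values $12,5,1$ at the distances $0,1,2$ from a base vertex, and $0$ elsewhere. Applying $A-4$ to it gives the values $12,3,1,1$ at the distances $0,1,2,3$, and $0$ elsewhere. Let $u$ be its pushforward to $\cA_3/N_3$. Pushforward commutes with $A$, and all the values above are nonnegative. So
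\begin{equation}\label{eq:test}
\sum_vu(v)=204,\qquad
\big(u,(A-4)u\big)\ge12\cdot12+12\cdot5\cdot3+132=456 .
\end{equation}

In particular, the finite connected subgraph induced on the support of $u$ has spectral radius greater than $4$. Take the mirrors lying over this subgraph, weighted by its Perron--Frobenius eigenvector. By the last part of Lemma~\ref{lem:rank2} they satisfy \eqref{eq:positive}. Hence $C$ is finite, by Proposition~\ref{prop:nori} applied to $N_3$.

Now choose a neat finite index normal subgroup of $\U(P_3)$ contained in $N_3$. On the corresponding surface, each vertex of $\cA_3/N_3$ gives a divisor. These divisors have the same $\lambda$-degree $\ell$, and their intersection matrix is $\frac\ell4(A-4)$. By the Hodge index theorem, $A-4$ is negative semidefinite on the functions with sum zero. On the constants it has eigenvalue $8$. Then \eqref{eq:test} gives
\[
456\le\frac{8\cdot204^2}{208\,|C|},\qquad\text{so}\quad|C|\le3 .
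\]

The group $\U(P_3)/\mu_{10}N_3$ is an extension of $\PGU_3(4)=\operatorname{PSU}_3(4)$ by $C$. The group $\operatorname{PSU}_3(4)$ is simple and has trivial Schur multiplier \cite{Atlas}. Since $|C|\le3$, the extension is central, and so it is a direct product. We get a surjection $\chi\colon\U(P_3)\to C$ which kills the scalars and all $s_e$.

Let $e_1,e_2$ be the standard unit vectors of $P_3$. As $5\nmid|C|$, the homomorphism $\chi$ kills the reflections of order $10$. Such a reflection normally generates the $(2,3,10)$ triangle group. So by Lemma~\ref{lem:rank2}, $\chi$ kills the stabilizer of the mirror of $e_2$, and in particular $s_r$ for $r=(\varphi^{-1},\varphi,0)$. Since $\la r,e_1-e_2\ra=\varphi$, the reflection $s_{e_1-e_2}$ is conjugate to $s_r$, and it is killed as well.

The graph $\cA_3$ is connected, the stabilizer of a vertex is transitive on its neighbors, and $s_{e_1-e_2}$ reverses an edge. So this reflection and the stabilizer of the mirror of $e_2$ generate $\U(P_3)$. Therefore $C=1$.
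\end{proof}

\begin{lemma}\label{lem:A4}
The graph $\cA_4$ is connected.
\end{lemma}
\begin{proof}
By \eqref{eq:siegel} and Lemma~\ref{lem:local}(1,4), the mirrors of the unit vectors of $P_3$ have density at least $0.78\,B_3>1$. So Proposition~\ref{prop:nori} applies.
\end{proof}

\section{Squares in the frame complex}\label{sec:squares}

Let $e_1,e_2,e_3$ be the standard unit vectors of $P_4$, and let $\tau_i$ be the reflection which multiplies $e_i$ by $\zeta$. In this section we prove

\begin{theorem}\label{thm:rank4}
Let $N\subset\Gamma_4$ be a normal subgroup which contains $N_4$ and all the commutators $[\tau_i,\gamma]$, for $\gamma\in\Gamma_4$ and $i=1,2,3$. Then $N=\Gamma_4$.
\end{theorem}

Write $V=\bF_{16}^4$, $\Delta=\Delta_4$ and $\widetilde\Delta=\cA_4/N$. By Section~\ref{sec:level}, $\widetilde\Delta\to\Delta$ is a connected regular cover with group $C=\Gamma_4/N$. The reflections $\tau_i$ act on $\widetilde\Delta$ and commute with $C$. We say that a cycle in $\Delta$ is \emph{closed} if it lifts to a cycle in $\widetilde\Delta$. All triangles are closed.

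In this section the words \emph{plane} and \emph{point} mean subspaces of $V$ of dimensions $2$ and $1$. We fix $\omega\in\bF_4\setminus\bF_2$. Note that $\bar\omega=\omega$ and $1+\omega+\omega^2=0$.

\subsection{Squares and their centers}

A nondegenerate plane $\Pi\subset V$ has $5$ isotropic points. Its other $12$ points form $6$ orthogonal pairs, which we call \emph{frames}. Let $z\in\Pi$ be a nonzero isotropic vector. The vectors $b\in\Pi$ with $h(b)=1$ and $\la b,z\ra=\omega^2$ form one coset of $\bF_4z$. They make up two frames,
\begin{equation}\label{eq:frames}
\{b,\ b+\omega z\}\quad\text{and}\quad\{b+z,\ b+\omega^2z\}.
\end{equation}
This pair of frames depends only on $z$ modulo $\mu_5$. Conversely, in two distinct frames one can choose vectors $b,b'$ of norm $1$ with $\la b,b'\ra=\omega$, and take $z=b+b'$. So the $15$ pairs of frames correspond bijectively to the $15$ classes of $z$. We call the point spanned by $z$ the \emph{center} of the pair. The three pairs with a given center come from $z,\omega z,\omega^2z$, and they partition the six frames.

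\begin{definition}
A \emph{square} consists of a nondegenerate plane $\Pi$, two distinct frames of $\Pi$, and two distinct frames of $\Pi^\perp$. Choosing points $a,a'$ in the first two frames and $c,c'$ in the other two gives a cycle $(a,c,a',c')$. We call the square \emph{closed} if this cycle is closed. Since triangles are closed, this is independent of the choices.

Let $p\ne q$ be orthogonal isotropic points. The pair $(p,q)$ is \emph{null} if every square with centers $p\subset\Pi$ and $q\subset\Pi^\perp$ is closed. This relation is symmetric.
\end{definition}

Fix two frames of $\Pi^\perp$. Then the relation ``equal, or forming a closed square with the two fixed frames'' is an equivalence relation on the frames of $\Pi$. We refer to this as \emph{transitivity}.

By \eqref{eq:frames}, a square with centers $p,q$ is given by vectors $z\in p$, $w\in q$ and an orthonormal pair $b\in\Pi$, $d\in\Pi^\perp$ such that
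\begin{equation}\label{eq:data}
\la b,z\ra=\omega^2,\qquad\la d,w\ra=\omega,\qquad\la b,w\ra=\la d,z\ra=0 .
\end{equation}
Its frames are those containing $b$, $b'=b+z$, $d$ and $d'=d+w$. We denote it by $[b,d;z,w]$. Note that $\la b,b'\ra=\omega$ and $\la d,d'\ra=\omega^2$.

\subsection{Moving the plane}

\begin{lemma}\label{lem:antiprism}
Whether $[b,d;z,w]$ is closed depends only on the classes of $z$ and $w$ modulo $\mu_5$. It is unchanged if $(z,w)$ is replaced by $(\omega z,\omega^2w)$.
\end{lemma}
\begin{proof}
Let $a,a',c,c'$ be the other points of the frames containing $b,b',d,d'$. Consider the vectors
\[
y_1=\omega b+d,\quad y_2=\omega b'+d,\quad y_3=\omega b'+d',\quad y_4=\omega b+d'.
\]
Each has norm $\omega$. Cyclically consecutive ones are orthogonal, since $\omega^2\la b,b'\ra+1=0$ and $\omega^2+\la d,d'\ra=0$. Moreover,
\[
y_1\perp a,c,\qquad y_2\perp c,a',\qquad y_3\perp a',c',\qquad y_4\perp c',a .
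\]
So the cycles $(a,c,a',c')$ and $(y_1,y_2,y_3,y_4)$ bound a band of eight triangles. Thus the square is closed iff the cycle
\[
D(y;z,w)=(y,\ y+\omega z,\ y+\omega z+w,\ y+w),\qquad y=\omega b+d,
\]
is closed.

For fixed $z,w$, the orthonormal solutions of \eqref{eq:data} are obtained from one of them by
\begin{equation}\label{eq:shift}
(b,d)\mapsto(b+\alpha z+\beta w,\ d+\omega^2\bar\beta z+\alpha'w),
\qquad\alpha,\alpha'\in\bF_4,\quad\beta\in\bF_{16}.
\end{equation}
By \eqref{eq:frames}, changing $\alpha$ and $\alpha'$ does not change the square. Let $u\in\mu_5$ and $\beta\in\bar u\,\bF_4$. Take $\alpha=\alpha'=\omega u\beta$. Then \eqref{eq:shift} preserves the vector $\omega ub+d$. But $[b,d;z,w]=[ub,d;uz,w]$, and this square is closed iff $D(\omega ub+d;uz,w)$ is closed. So this substitution preserves closedness. The lines $\bar u\,\bF_4$ span $\bF_{16}$, which proves the first claim. Accordingly, we may speak of closed pairs $(z,w)$.

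There are $64$ vectors $y$ with $h(y)=\omega$, $\la y,z\ra=1$ and $\la y,w\ra=\omega$. There are $256$ pairs $(b,d)$, and by \eqref{eq:shift} the map $(b,d)\mapsto\omega b+d$ is four-to-one. So every such $y$ occurs. The cycle $D(y;\omega^2w,\omega z)$ is $D(y;z,w)$ traversed backwards. Hence $(z,w)$ is closed iff $(\omega^2w,\omega z)$ is closed.

On the other hand, $[b,d;z,w]$ and $[d,b;\omega w,\omega^2z]$ have the same four frames, because $d+\omega w\perp d'$ and $b+\omega^2z\perp b'$. So $(z,w)$ is closed iff $(\omega w,\omega^2z)$ is closed. By the previous paragraph, this holds iff $(\omega z,\omega^2w)$ is closed.
\end{proof}

\subsection{Diagonal symmetries}

We also write $e_i$ for the image of $e_i$ in $V$.

\begin{lemma}\label{lem:seed}
Let $p\ne q$ be orthogonal isotropic points. If $p$ or $q$ is orthogonal to one of $e_1,e_2,e_3$, then $(p,q)$ is null.
\end{lemma}
\begin{proof}
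Say $q\perp e_1$. Then $p\not\perp e_1$, since otherwise $e_1$ would lie in $(p+q)^\perp=p+q$. So $p$ and $e_1$ span a nondegenerate plane $\Pi$, and $q\subset\Pi^\perp$.

Let $a\subset\Pi$ and $c,c'\subset\Pi^\perp$ be nonisotropic points. Lift $c$ and $c'$ to unit vectors of $P_4$ orthogonal to $e_1$. This gives vertices $\tilde c,\tilde c'$ of $\widetilde\Delta$ fixed by $\tau_1$. The lift of the path $(c,a,c')$ starting at $\tilde c$ ends at $\gamma\tilde c'$ for some $\gamma\in C$. This vertex is also fixed by $\tau_1$, because $\tau_1$ commutes with $C$. Applying $\tau_1$ to the lifted path, we see that the cycle $(c,a,c',\tau_1a)$ is closed.

The reflection $\tau_1$ fixes the frame of $\Pi$ containing $e_1$ and cyclically permutes the other five. By transitivity, any two of these five form a closed square with any two frames of $\Pi^\perp$. Two of the three pairs with center $p$ consist of such frames. So there is $z\in p$ such that $(z,w)$ is closed for all nonzero $w\in q$. By Lemma~\ref{lem:antiprism}, $(p,q)$ is null.
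\end{proof}

\begin{proposition}\label{prop:squares}
Every square is closed.
\end{proposition}
\begin{proof}
Fix an isotropic point $q$, spanned by a vector $w$. There are $80$ other isotropic points in $q^\perp$. Let $\Omega$ be the set of those $p$ among them for which $(p,q)$ is null. We must show that $|\Omega|=80$. Call a nondegenerate plane $\Pi\subset q^\perp$ \emph{full} if its five isotropic points lie in $\Omega$.

\smallskip
\emph{Step 1. A nondegenerate plane containing two points of $\Omega$ is full.} The pairs of frames with these two centers form two disjoint perfect matchings of the six frames. Their union is a hexagon, so it is connected. The claim follows by transitivity.

\smallskip
\emph{Step 2. If there is a full plane $\Pi$, then $|\Omega|\in\{5,20,80\}$. If a second full plane meets $\Pi$ in a nonisotropic point, then $|\Omega|=80$.} Choose a basis $z_0,z_\infty$ of $\Pi$ consisting of isotropic vectors with product $1$. The isotropic points of $\Pi$ are spanned by $z_\infty$ and by $z_\alpha=z_0+\alpha z_\infty$, $\alpha\in\bF_4$. Let
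\[
A_\alpha=\{\beta\in\bF_{16}\mid z_\alpha+\beta w\text{ spans a point of }\Omega\},
\qquad\alpha\in\bF_4\cup\{\infty\}.
\]
Each $A_\alpha$ contains $0$. The nondegenerate planes in $q^\perp$ are the graphs $\{x+f(x)w\}$ of the linear forms $f$ on $\Pi$. By Step 1, if $f(z_\alpha)\in A_\alpha$ for two values of $\alpha$, then this holds for all five.

Taking $f(z_\infty)=0$ gives $A_\alpha=A_0$ for $\alpha\in\bF_4$. Taking $f(z_0)=0$ gives $A_\alpha=\alpha A_\infty$ for $\alpha\in\bF_4^*$. Finally, $A_0+A_\infty\subset A_1$. So the five sets are equal to one $\bF_4$-subspace $A\subset\bF_{16}$, and $|\Omega|=5|A|$. If $\dim A\le1$, then any $f$ whose graph is full vanishes at some $z_\alpha$. In that case every other full plane meets $\Pi$ in an isotropic point.

\smallskip
\emph{Step 3.} Complete $e_1,e_2,e_3$ to an orthonormal basis of $V$, and write $w=(w_1,w_2,w_3,w_4)$. By Lemma~\ref{lem:seed} we may assume that $w_1w_2w_3\ne0$. Then the planes $\{e_i,w\}^\perp$, $i=1,2,3$, are distinct and nondegenerate. By the same lemma they are full. The first two meet in the point $(0:0:\bar w_4:\bar w_3)$, which is nonisotropic if $w_3\bar w_3\ne w_4\bar w_4$, and similarly for the other pairs. So by Step 2 we have $|\Omega|=80$, unless all four numbers $w_i\bar w_i$ are equal. Call the points with this last property \emph{balanced}.

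Finally, let $q$ be balanced. By what we have just proved and by symmetry, every isotropic point $p\ne q$ in $q^\perp$ which is not in $\Omega$ is balanced. There are at most $25$ balanced points in $q^\perp$, since such a point is determined by $(p_1:p_2:p_3)\in\mu_5^3/\mu_5$. So $|\Omega|\ge55$, and $|\Omega|=80$ by Step~2.
\end{proof}

\subsection{Triviality of the cover}

We use the following theorem of Bennett and Shpectorov \cite{BS04}, which underlies their proof of Phan's theorem. For a $4$-dimensional unitary space over $\bF_{q^2}$ with $q\ge4$, the order complex of the poset of nonzero proper nondegenerate subspaces is connected and simply connected. We need the case $q=4$.

\begin{proof}[Proof of Theorem~\ref{thm:rank4}]
Let $T\subset V$ be a nonzero proper nondegenerate subspace. Choose a nonisotropic point $c\subset T^\perp$. Lifting the paths $(a,c,a')$ identifies with each other the fibers of $\widetilde\Delta\to\Delta$ over all the nonisotropic points of $T$.

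This identification does not depend on $c$. For $\dim T=1$ there is nothing to check, and for $\dim T=3$ the point $c$ is unique. For $\dim T=2$ the claim is that all cycles $(a,c,a',c')$ with $a,a'\subset T$ and $c,c'\subset T^\perp$ are closed. If $a,a'$ or $c,c'$ lie in one frame, this holds because triangles are closed. Otherwise it is Proposition~\ref{prop:squares}.

For $T\subset T'$ we may choose $c\subset T'^\perp$, so the identifications are compatible with inclusions. They define a covering space of the order complex, and by \cite{BS04} it has a section. This gives a lift $\sigma(a)\in\widetilde\Delta$ of each vertex $a$ of $\Delta$, compatible with all the identifications.

If $a\perp a'$ and $c$ is a nonisotropic point orthogonal to both, then $(a,c,a')$ is a triangle. So $\sigma(a)$ and $\sigma(a')$ are adjacent. Thus $\sigma$ is a section of the connected cover $\widetilde\Delta\to\Delta$, and $C=1$.
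\end{proof}

\section{The main theorem}\label{sec:main}

Recall the lattices $M_i$ of Section~\ref{sec:chain}. Let $R_i\subset\U(M_i)$ be the normal subgroup generated by all the complex reflections preserving $M_i$.

\begin{theorem}\label{thm:chain}
For $0\le i\le4$, the group $R_i$ has finite index in $\U(M_i)$. For $i=0$ one has $\U(L)=\mu_{10}R_0$.
\end{theorem}
\begin{proof}
Let $G=\U(M_i)/\mu_{10}R_i$. Consider the decomposition
\[
M_i=\cO g_1\oplus\dots\oplus\cO g_i\oplus\Pi_{i+1}\oplus\dots\oplus\Pi_4,
\]
and call an isometry a \emph{block scalar} if it is a scalar on each summand. Every summand but the last is positive definite and has an orthogonal basis. So a block scalar is a scalar times a product of reflections, and it is trivial in $G$.

Let $S_j\subset\U(L)$ be the subgroup fixing the vectors $r_1,\dots,r_j$. Since $L$ is unimodular, restriction identifies $S_j$ with the group of isometries of $M_j$ acting trivially on $M_j^*/M_j$. In particular, $S_i$ has finite index in $\U(M_i)$, and $S_0=\U(L)$. So it suffices to prove that $S_i$ has trivial image in $G$.

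Let $i\le j\le3$ and $\gamma\in S_j$. The group $W(M_j)$ is contained in both $S_j$ and $R_i$. By Proposition~\ref{prop:transitive} there is $w\in W(M_j)$ with $w\gamma(r_{j+1})=ur_{j+1}$ for some $u\in\mu_{10}$. Composing $w\gamma$ with the block scalar equal to $u^{-1}$ on $\Pi_{j+1}$ and to $1$ on the other summands gives an element of $S_{j+1}$. So $S_j$ and $S_{j+1}$ have the same image in $G$. Hence so do $S_i$ and $S_4$.

Halving the form identifies $M_4$ with $P_4$, the vectors $g_1,g_2,g_3$ with $e_1,e_2,e_3$, and the group $S_4$ with $\Gamma_4$. Let $N$ be the kernel of $\Gamma_4\to G$. The unit vectors of $P_4$ are roots of $M_i$, so their reflections $s_e$ lie in $N$. The element $-1\in\Gamma_4$ acts on $M_i$ as $-s_{r_{i+1}}\cdots s_{r_4}$, so it also lies in $N$. Thus $N\supset N_4$.

Each of $\tau_1,\tau_2,\tau_3$ is the restriction to $M_4$ of a block scalar. This block scalar normalizes $S_4$ and is trivial in $G$. So $N$ contains the commutators of $\tau_1,\tau_2,\tau_3$ with $\Gamma_4$. By Theorem~\ref{thm:rank4}, $N=\Gamma_4$.
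\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lattice $M_i$ is hyperbolic of rank $8-i$. So Theorem~\ref{thm:chain} gives the first statement, and also the second for $3\le n\le7$. For $n=1,2$, Lemma~\ref{lem:rank2} and Proposition~\ref{prop:rank3} show that the images of $\Gamma_2$ and $\Gamma_3$ in $\PU(n,1)$ are generated by reflections.
\end{proof}

\begin{remark}\label{rem:limit}
The next lattice of even rank is $P_{10}$. By \eqref{eq:siegel}, the roots of $P_{10}$ orthogonal to a given root have density only about $4^7B_9\approx0.2$ on its mirror. So the estimate in Lemma~\ref{lem:connected} fails at the first step. We do not know whether $\PU(P_k)$ is generated by reflections for any $k\ge9$.
\end{remark}

\end{document}
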